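\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\def\IQ{\mathbb Q}
\def\IZ{\mathbb Z}
\def\IC{\mathbb C}
\def\IF{\mathbb F}
\def\IP{\mathbb P}
\def\Qbar{\overline{\IQ}}
\def\Zbar{\overline{\IZ}}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\q{\mathfrak q}
\def\fr{\mathfrak r}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}

\title{Siegel's theorem over a field of infinite degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By theorems of Siegel, Mahler and Faltings, a hyperbolic curve has only finitely many $S$-integral points over a number field. We prove that this finiteness can persist in infinite degree, for all curves and all $S$ at once. Our results are as follows.
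\begin{enumerate}
\item There is a real multiquadratic field $L$ of infinite degree such that, over every finite extension of $L$, every hyperbolic curve has finitely many $S$-integral points for every finite set $S$ of rational primes.
\item There is a sequence of distinct real quadratic fields such that any given hyperbolic curve, over any given number field, acquires new $S$-integral points from only finitely many of them.
\end{enumerate}
Item (1) includes the $S$-unit equation, which Siksek and Visser have shown to have infinitely many solutions over certain $\IZ_\ell$-extensions. Item (2) implies unconditionally that every hyperelliptic curve of genus at least two has infinitely many quadratic twists with only trivial rational points.
\end{abstract}

\maketitle

\section{Introduction}
The subject of this article is the finiteness of integral points on curves over subfields of $\Qbar$ of infinite degree. By a curve we mean a smooth, geometrically connected curve. If $X$ arises from a projective curve of genus $g$ by removing $r\geq 0$ geometric points, then $X$ is called \emph{hyperbolic} when $2g-2+r>0$. We write $\Zbar$ for the ring of all algebraic integers.

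\begin{definition}[Integral sets]\label{def:integral}
Let $X$ be a curve over a subfield of $\Qbar$. A set $\Sigma\subset X(\Qbar)$ is \emph{integral} if for every regular function $f$ on $X_{\Qbar}$ there is an integer $N\geq1$ with $f(\Sigma)\subset\Zbar[1/N]$. We say that \emph{Siegel's theorem holds over} a field $L\subset\Qbar$ if $\Sigma\cap X(L)$ is finite for every hyperbolic curve $X$ over $L$ and every integral set $\Sigma\subset X(\Qbar)$.
\end{definition}

On a projective curve every set is integral, so the definition includes the Mordell conjecture over $L$. Siegel's theorem holds over every number field. For affine curves this is due to Siegel, Mahler and Lang (see \cite{Siegel,Lang}), and for projective curves to Faltings \cite{Faltings83}. The basic case is $X=\IP^1\setminus\{0,1,\infty\}$, which amounts to the unit equation
\begin{equation}\label{eq:unit}
u+v=1,\qquad u,v\in\cO_L[1/N]^\times .
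\end{equation}

Let us recall what is known in infinite degree. Bombieri and Zannier \cite{BoZa} proved that Northcott's finiteness theorem remains true in the compositum of all quadratic fields. Siegel's theorem does not: for every $k\geq3$, a root $u$ of $t^2-2^kt+2^k$ gives a solution of \eqref{eq:unit} with $N=2$. The cyclotomic $\IZ_\ell$-extensions of $\IQ$ resemble number fields in many respects, but Siksek and Visser \cite{SiksekVisser} showed that for $\ell\in\{2,3,5,7\}$ they contain infinitely many solutions of \eqref{eq:unit} with $N=\ell$. In the positive direction, there are congruence criteria for \eqref{eq:unit} to have no solution at all when $N=1$; see Triantafillou \cite{Triantafillou}, and Freitas, Kraus and Siksek \cite{FKS}. No criterion for insolubility can apply when $N$ is even, because of the solution $(2,-1)$.

For curves of positive genus, the closest work is that of Mazur and Rubin \cite{MazurRubin}. They proved that such a curve over a number field $K$ gains no points in infinitely many cyclic extensions of suitable prime degree, provided all endomorphisms of its Jacobian are defined over $K$. Iteration gives extensions of infinite degree in which the given curve gains no points. Their method keeps Mordell--Weil groups from growing. It has no counterpart for \eqref{eq:unit}, since the unit rank is unbounded in every infinite tower of number fields. As far as we know, the following question was open even for the single curve $\IP^1\setminus\{0,1,\infty\}$.

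\begin{question}\label{question}
Does Siegel's theorem hold over some subfield of $\Qbar$ of infinite degree?
\end{question}

Our first result gives an affirmative answer.

\begin{theorem}\label{thm:main}
There are uncountably many fields $L$ of infinite degree, each a compositum of real quadratic fields, such that Siegel's theorem holds over every finite extension of $L$.
\end{theorem}

\begin{corollary}\label{cor:unit}
Let $L'$ be a finite extension of a field $L$ as in Theorem \ref{thm:main}, and let $N\geq1$.
\begin{enumerate}
\item[(a)] The equation $u+v=1$ has finitely many solutions in $\cO_{L'}[1/N]^\times$.
\item[(b)] The elliptic curves over $L'$ whose $2$-torsion is $L'$-rational, and which have potentially good reduction at all primes not dividing $N$, have finitely many $j$-invariants.
\end{enumerate}
\end{corollary}

We do not know whether the hypothesis on the $2$-torsion in (b) can be removed for a suitable $L$.\\

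The fields of Theorem \ref{thm:main} are built one square root at a time. Our second result supplies the square roots.

\begin{theorem}\label{thm:stable}
There is a sequence $(D_n)_{n\geq1}$ of pairwise coprime squarefree integers $D_n>1$ with the following property. For every number field $K$, every hyperbolic curve $X$ over $K$, and every integral set $\Sigma\subset X(\Qbar)$, we have
$$\Sigma\cap X\big(K(\sqrt{D_n})\big)=\Sigma\cap X(K)\qquad\text{for all sufficiently large }n.$$
\end{theorem}

This statement is of interest when $X$ has infinitely many integral quadratic points. Such curves were described by Harris and Silverman \cite{HarrisSilverman} in the projective case, and by Corvaja and Zannier \cite{CorvajaZannier} and Levin \cite{Levin} in the affine case. The most familiar ones are the hyperelliptic curves.

\begin{corollary}\label{cor:twists}
Let $K$ be a number field, let $f\in K[x]$ be squarefree, and let $N\geq1$. For all sufficiently large $n$, the equation $D_ny^2=f(x)$ has
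\begin{enumerate}
\item[(a)] no solution with $x\in K$ and $y\in K^\times$, if $\deg f\geq5$;
\item[(b)] no solution with $x\in\cO_K[1/N]$ and $y\in K^\times$, if $\deg f\geq3$.
\end{enumerate}
\end{corollary}

Over $\IQ$, Granville \cite{Granville} deduced from the $abc$ conjecture that most twists of a hyperelliptic curve of genus at least three have only trivial rational points. Legrand \cite{Legrand} obtained twists without points unconditionally, by local obstructions, under hypotheses on $f$. Corollary \ref{cor:twists} needs no such hypotheses, but it says nothing about density.

The proof of Theorem \ref{thm:stable} has an arithmetic part and a geometric part. In the first we construct integers $D$ whose prime factors, in a large Galois field, have a sufficiently random graph of quadratic residue symbols. We show that this restricts the $2$-extensions of $K(\sqrt D)$ with bounded ramification so strongly that integral points over $K(\sqrt D)$ must lift to an \'etale double cover, after an extension of $K$ that does not depend on $D$. In the second part we repeat this lifting until it contradicts Faltings' theorems. The argument is not effective.

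The link between residue symbols and unramified $2$-extensions of quadratic fields goes back to R\'edei and Reichardt \cite{RedeiReichardt}; for the language of graphs see Feng \cite{Feng}. The symbols between conjugate primes are the spins of Friedlander, Iwaniec, Mazur and Rubin \cite{FIMR}. Chebotarev's theorem does not control them, and we use a pigeonhole argument instead, in the spirit of the construction of solvable extensions by Shafarevich and Neukirch (see \cite[Ch.~IX]{NSW}).

\section{Definitions and basic properties of integral sets and covers}\label{sec:basic}

All number fields are subfields of $\Qbar$, and all primes are finite primes. We write $\Gamma_K=\Gal(\Qbar/K)$. Homomorphisms from $\Gamma_K$ to finite groups are understood to be continuous. Such a homomorphism is \emph{unramified outside $N$} if it kills the inertia groups at all primes not dividing $N$. We let $K^{[N]}$ be the compositum of $K$ and all its quadratic extensions that are unramified at the primes not dividing $N$. By Hermite's theorem, $K^{[N]}$ is a number field.

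\begin{lemma}\label{lem:integral}
Let $\pi:Y\to X$ be a finite morphism of curves over a number field $K$, and let $\Sigma\subset X(\Qbar)$ be integral.
\begin{enumerate}
\item[(a)] The set $\pi^{-1}(\Sigma)$ is integral.
\item[(b)] \textup{(Chevalley--Weil)} If $\pi$ is \'etale, there is an $N$ such that, for all $y\in\pi^{-1}(\Sigma)$, the extension $K(y)/K(\pi(y))$ is unramified at the primes not dividing $N$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) holds because each regular function on $Y_{\Qbar}$ satisfies a monic equation whose coefficients are regular on $X_{\Qbar}$. For (b), embed $X$ as a closed subvariety of an affine or projective space, and let $\mathcal X$ be its closure over $\cO_K[1/N]$. If $N$ is sufficiently divisible, then $\pi$ extends to a finite \'etale cover of $\mathcal X$, and every $x\in\Sigma$ extends to an $\cO_{K(x)}[1/N]$-point of $\mathcal X$. The pull-back of the cover to this point is finite \'etale.
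\end{proof}

Besides the Mordell conjecture we need its generalisation to abelian varieties.

\begin{theorem}[Faltings \cite{Faltings94}]\label{thm:Faltings}
Let $J$ be an abelian variety over a number field $K$. An irreducible closed subvariety of $J_{\Qbar}$ in which the points of $J(K)$ are Zariski dense is a translate of an abelian subvariety.
\end{theorem}

Next we introduce the covers to be used. Let $H$ be the group, of order $32$, of all triples
$$h=\left(\alpha,\ \beta,\ \begin{pmatrix}1&a&c\\0&1&b\\0&0&1\end{pmatrix}\right)\in\IZ/4\IZ\times\IZ/4\IZ\times\mathrm{GL}_3(\IF_2)$$
with $\alpha\equiv a$ and $\beta\equiv b \pmod 2$. The map $h\mapsto\bar h=(a,b)$ is a homomorphism onto $V=\IF_2^2$. Its kernel $Z$ is central, and we identify $Z$ with $\IF_2^3$ by means of $(\alpha/2,\beta/2,c)$. If $\bar h=(a,b)$ and $\bar h'=(a',b')$, then squares and commutators lie in $Z$ and are given by
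\begin{equation}\label{eq:H}
h^2=(a,b,ab),\qquad h^{-1}h'^{-1}hh'=(0,0,ab'+a'b).
\end{equation}

Fix an embedding $\Qbar\subset\IC$, and put $H^1(X)=\Hom(\pi_1(X(\IC)),\IF_2)$. Each non-zero $\chi\in H^1(X)$ defines a connected \'etale double cover $X_\chi\to X$ over $\Qbar$. We call a subspace $W\subset H^1(X)$ \emph{large} if $\dim W\geq3$, or if $X$ is affine and $\dim W\geq2$. For hyperbolic $X$ the space $H^1(X)$ is itself large.

\begin{lemma}\label{lem:cover}
Let $W\subset H^1(X)$ be large. Then there is an \'etale $H$-torsor $Y\to X$ over $\Qbar$ such that, for each non-zero linear form $\ell:V\to\IF_2$, the quotient of $Y$ by the kernel of $h\mapsto\ell(\bar h)$ is $X_\chi$ for a non-zero $\chi\in W$.
\end{lemma}
\begin{proof}
By the Riemann existence theorem, it suffices to find linearly independent $\chi_1,\chi_2\in W$ such that $(\chi_1,\chi_2):\pi_1(X(\IC))\to V$ lifts to $H$. If $X$ is affine, the fundamental group is free and any such pair will do. If $X$ is projective, lift the images of standard generators $\alpha_1,\beta_1,\dots,\alpha_g,\beta_g$ arbitrarily. By \eqref{eq:H}, the surface relation holds for the lifts precisely when
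$$\sum_{i=1}^g\big(\chi_1(\alpha_i)\chi_2(\beta_i)+\chi_1(\beta_i)\chi_2(\alpha_i)\big)=0.$$
For fixed $\chi_1\neq0$ this is one linear condition on $\chi_2$. As $\dim W\geq3$, it has a solution $\chi_2\in W\setminus\{0,\chi_1\}$.
\end{proof}

\section{Harmonic sets in random graphs with a free group action}\label{sec:graphs}

Let $G$ be a finite group, and let $w:G\to\IF_2$ satisfy $w(1)=0$ and $w(\delta^{-1})=w(\delta)$. The group $G$ acts on $\Omega=G\times\{1,\dots,k\}$ by left multiplication. A \emph{$w$-graph of length $k$} is a symmetric $G$-invariant function $[\cdot,\cdot]:\Omega\times\Omega\to\IF_2$ such that $[(\delta,i),(1,i)]=w(\delta)$ for all $\delta$ and $i$. We set
$$e(i,j,\delta)=[(\delta,i),(1,j)],$$
so that $e(j,i,\delta)=e(i,j,\delta^{-1})$. The values $e(i,j,\delta)$ with $i<j$ can be chosen freely, and they determine the graph.

\begin{definition}[Harmonic sets]
A subset of $\Omega$ is \emph{harmonic} if its indicator function $x:\Omega\to\IF_2$ satisfies
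$$\sum_{\omega'\in\Omega}[\omega',\omega]\big(x(\omega')+x(\omega)\big)=0\qquad\text{for all }\omega\in\Omega.$$
\end{definition}

\begin{lemma}\label{lem:graph}
For all sufficiently large $k$ there is a $w$-graph of length $k$ for which $\Omega$ has no partition into three non-empty harmonic sets.
\end{lemma}
\begin{proof}
Choose the $e(i,j,\delta)$ with $i<j$ independently and uniformly at random. An ordered partition into three non-empty sets is encoded by the pair of indicator functions of the first two. This is a map $v:\Omega\to\IF_2^2$ with image $\{(0,0),(1,0),(0,1)\}$.

Let $U$ be the vector space of all maps $G\to\IF_2^2$. Given $v$, define $v_i^\delta\in U$ by $v_i^\delta(\gamma)=v(\gamma\delta,i)$, and write $v_i=v_i^1$. If the three sets are harmonic, then
\begin{equation}\label{eq:row}
\sum_{i=1}^k\sum_{\delta\in G}e(i,j,\delta)\,(v_i^\delta+v_j)=0\qquad(1\leq j\leq k).
\end{equation}
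Indeed, the value of the left side at $\gamma$ is the sum that defines harmonicity at $\omega=(\gamma,j)$. Let $A\subset U$ be the affine span of all the $v_i^\delta$, and let $m=\dim A\leq2|G|$.

We first bound the probability of \eqref{eq:row} for fixed $v$. Choose a set $I$ of at most $m+1$ indices such that the $v_i^\delta$ with $i\in I$ already span $A$ affinely. For each $j\notin I$, the vectors $v_i^\delta+v_j$ with $i\in I$ span the $m$-dimensional direction space of $A$. Condition on all random variables other than the $e(i,j,\delta)$ with $i\in I$ and $j\notin I$. Then the left sides of \eqref{eq:row} for $j\notin I$ are independent, and each is uniformly distributed on a set of $2^m$ elements. So \eqref{eq:row} has probability at most $2^{-m(k-m-1)}$.

Next we count the maps $v$ that lead to a given $A$. Evaluation at $1\in G$ is an affine map $A\to\IF_2^2$ whose image contains the three values of $v$. It is therefore surjective, and exactly a quarter of the elements of $A$ take the value $(1,1)$ at $1$. No $v_i$ is among these elements. Since $v_1,\dots,v_k$ determine $v$, there are at most $(\tfrac34\cdot2^m)^k$ such maps $v$.

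Hence the expected number of partitions into three non-empty harmonic sets is at most
$$\Big(\frac34\Big)^k\sum_{A}2^{\dim A\,(\dim A+1)},$$
where $A$ runs over the affine subspaces of $U$. The sum depends only on $G$, so the bound is less than $1$ for large $k$.
\end{proof}

\section{Application to quadratic residue symbols}\label{sec:rigid}

Throughout this section, $F/\IQ$ is a finite Galois extension with group $G$, and $N$ is a positive even integer. Let $D>1$ be squarefree, and suppose that its prime factors do not divide $N$ and are unramified in $F$. Let $T$ be the set of primes of $F$ that divide $D$.

We call a character $\chi:\Gamma_F\to\IF_2$ \emph{admissible} if it is unramified outside $ND$, and vanishes on $\Delta\cap\Gamma_{F(\sqrt D)}$ for every decomposition group $\Delta\subset\Gamma_F$ at a prime in $T$. Its \emph{support} is the set of primes in $T$ at which it ramifies. The admissible characters form a group, and the support of a sum is the symmetric difference of the supports. The character of $F(\sqrt D)/F$ is admissible with support $T$.

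\begin{definition}[Rigid integers]\label{def:rigid}
An integer $D$ as above is \emph{rigid} for $(F,N)$ if
\begin{enumerate}
\item[(R1)] every prime factor of $D$ splits completely in $F^{[N]}$, and
\item[(R2)] $T$ has no partition into three non-empty supports of admissible characters.
\end{enumerate}
\end{definition}

To construct rigid integers, let $F'$ be the compositum of $F^{[N]}$ and the ray class field of $F$ of modulus $8N\infty$. It is Galois over $\IQ$. Let $\cP$ be the set of primes of $F$ that lie above rational primes $q\nmid N$ splitting completely in $F'$. The group $G$ acts freely on $\cP$. Every $\q\in\cP$ has a totally positive generator $\pi_\q\equiv1\pmod{8N}$, and this generator is a local square at all places dividing $N\infty$. Moreover, since $F^{[N]}\subset F'$,
\begin{equation}\label{eq:squares}
\text{if $a\in F^\times$ has even order at all primes not dividing $N$, then $a\in F_\fr^{\times2}$ for all $\fr\in\cP$.}
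\end{equation}

For distinct $\q,\fr\in\cP$, let $[\q,\fr]\in\IF_2$ be $0$ if $\pi_\q$ is a square modulo $\fr$, and $1$ otherwise. Put $[\q,\q]=0$. By \eqref{eq:squares} the symbol does not depend on the choice of generator, so it is $G$-invariant. The Hilbert symbol $(\pi_\q,\pi_\fr)$ is trivial at every place other than $\q$ and $\fr$. Hilbert reciprocity thus gives $[\q,\fr]=[\fr,\q]$.

The \emph{spin} of $\q\in\cP$ is the function $\delta\mapsto[\delta\q,\q]$ on $G$. It has the two properties required of $w$ in Section \ref{sec:graphs}.

\begin{lemma}\label{lem:spin}
There is a spin $w$ with the following property. For every $w$-graph, of any length $k$, there are $\q_1,\dots,\q_k\in\cP$ above distinct rational primes such that
$$[\gamma\q_i,\delta\q_j]=[(\gamma,i),(\delta,j)]\qquad\text{for all }\gamma,\delta\in G\text{ and all }i,j.$$
\end{lemma}
\begin{proof}
By a \emph{condition} we mean a function $c:B\to\IF_2$ on a finite set $B\subset\cP$. A prime $\q\in\cP\setminus B$ \emph{satisfies} $c$ if $[\fr,\q]=c(\fr)$ for all $\fr\in B$. The primes in $B$ are unramified in $F'$, so the elements $\pi_\fr$ with $\fr\in B$ are independent modulo squares in $F'$. By Chebotarev's theorem, applied to primes of $F$ of degree one, every condition is satisfied by infinitely many primes.

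We claim that there are a spin $w$ and a condition $c_0$ such that every condition extending $c_0$ is satisfied by infinitely many primes of spin $w$. Suppose not. Start with the empty condition and go through the finitely many spins. For each spin, extend the current condition to one that only finitely many primes of that spin satisfy. The final condition is satisfied by finitely many primes altogether, a contradiction.

Now let a $w$-graph be given. We choose $\q_1,\dots,\q_k$ in turn. Take $\q_j$ of spin $w$, satisfying the extension of $c_0$ by $\delta\q_i\mapsto e(i,j,\delta)$ for $i<j$ and $\delta\in G$. There are infinitely many such primes. So we can also require that $\q_j$ is not conjugate to an earlier $\q_i$ or to a prime in the domain of $c_0$, which keeps the later extensions well defined. The asserted equalities follow from symmetry and $G$-invariance.
\end{proof}

\begin{proposition}\label{prop:rigid}
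There is a rigid integer for $(F,N)$.
\end{proposition}
\begin{proof}
Take $w$ from Lemma \ref{lem:spin}, a $w$-graph from Lemma \ref{lem:graph}, and primes $\q_1,\dots,\q_k$ that realise this graph. Let $D$ be the product of the rational primes below them. Then (R1) holds, and $(\gamma,i)\mapsto\gamma\q_i$ identifies $\Omega$ with $T$. For (R2) it suffices to show that the support $A$ of an admissible character is harmonic.

Let the character correspond to $F(\sqrt a)$. Then $a=a_0\prod_{\q\in A}\pi_\q$, where $a_0$ has even order at all primes not dividing $N$. Also, $D$ is a unit times $\prod_{\q\in T}\pi_\q$. Admissibility says that $a$ is a square in $F_\fr(\sqrt D)$ for every $\fr\in T$. Thus $a\in F_\fr^{\times2}$ if $\fr\notin A$, and $aD\in F_\fr^{\times2}$ if $\fr\in A$. In view of \eqref{eq:squares}, this means that
$$\sum_{\q\in A}[\q,\fr]=0\quad(\fr\in T\setminus A),\qquad\sum_{\q\in T\setminus A}[\q,\fr]=0\quad(\fr\in A).$$
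These are the equations that make $A$ harmonic.
\end{proof}

\section{From rigid integers to the lifting of quadratic points}\label{sec:lifting}

The following result is the only place where rigidity is used. What matters is that the field $K_2$ in it does not depend on $D$.

\begin{proposition}[Key Proposition]\label{prop:key}
Let $K$ be a number field, let $N$ be even, and put $K_1=K^{[N]}$ and $K_2=K_1^{[N]}$. Suppose that $D$ is rigid for a pair $(F,N')$ with $K_1\subset F$ and $N\mid N'$. Let $\varphi:\Gamma_{K(\sqrt D)}\to H$ be a homomorphism that is unramified outside $N$, and let $\psi$ be its composite with $H\to V$. Then there is a non-zero linear form $\ell:V\to\IF_2$ such that $\ell\circ\psi$ vanishes on $\Gamma_{K_2(\sqrt D)}$.
\end{proposition}
\begin{proof}
The inertia groups at primes dividing $D$ are contained in $\Gamma_F$, and they do not fix $\sqrt D$. Choose $\q_0\in T$, and an element $s$ of an inertia group at $\q_0$ with $s\sqrt D=-\sqrt D$. Then $\varphi(s^2)=1$. For $g\in\Gamma_{K(\sqrt D)}$ put
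$$\varphi'(g)=\varphi(sgs^{-1}),\qquad\psi'(g)=\psi(sgs^{-1}).$$
The homomorphism $\varphi'$ is again unramified outside $N$, and $\varphi'(sgs^{-1})=\varphi(g)$. Suppose that $\tau=gs$ is any inertia element at a prime dividing $D$ that moves $\sqrt D$. Then $\varphi(\tau^2)=1$ and $\tau^2=g\cdot sgs^{-1}\cdot s^2$, whence
\begin{equation}\label{eq:inertia}
\varphi(g)\varphi'(g)=1.
\end{equation}

We will use the following remark three times. Let $K\subset M\subset F$, and let $\lambda$ be a homomorphism from $\Gamma_{M(\sqrt D)}$ to an abelian group. If $\lambda$ is invariant under conjugation by $s$ and kills $s^2$, then $\lambda(gs)=\lambda(g)$ extends it to a homomorphism on $\Gamma_M$.

First, $\psi+\psi'$ extends in this way to $\Gamma_K$. At a prime not dividing $N$, the extension kills the inertia elements that fix $\sqrt D$. By \eqref{eq:inertia} it kills the others as well. So it vanishes on $\Gamma_{K_1}$, and therefore $\psi=\psi'$ on $\Gamma_{K_1(\sqrt D)}$.

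It follows that
$$\theta(g)=\varphi(g)^{-1}\varphi'(g)$$
maps $\Gamma_{K_1(\sqrt D)}$ into $Z$. Since $Z$ is central, $\theta$ is a homomorphism. It satisfies $\theta(sgs^{-1})=\theta(g)^{-1}=\theta(g)$, and it kills $s^2$. By the remark, $\theta$ and the restriction of $\psi$ to $\Gamma_{K_1(\sqrt D)}$ extend to homomorphisms
$$(\theta_1,\theta_2,\theta_3):\Gamma_{K_1}\to\IF_2^3,\qquad(\psi_1,\psi_2):\Gamma_{K_1}\to\IF_2^2$$
that vanish at $s$. At the primes not dividing $N$, they kill all inertia elements that fix $\sqrt D$. For an inertia element $\tau=gs$ as above, \eqref{eq:inertia} gives $\theta(\tau)=\varphi(g)^{-2}$. Hence, by \eqref{eq:H},
\begin{equation}\label{eq:pattern}
\theta_1(\tau)=\psi_1(\tau),\qquad\theta_2(\tau)=\psi_2(\tau),\qquad\theta_3(\tau)=\psi_1(\tau)\psi_2(\tau).
\end{equation}

We claim that $\theta_1,\theta_2,\theta_3$ restrict to admissible characters of $\Gamma_F$. They are unramified outside $N'D$. Let $\Delta\subset\Gamma_F$ be a decomposition group at a prime in $T$, let $\tau=gs\in\Delta$ be an inertia element that moves $\sqrt D$, and let $\sigma\in\Delta$ fix $\sqrt D$. The commutator of $\tau$ and $\sigma$ is an inertia element fixing $\sqrt D$. Therefore $\varphi(\sigma)=\varphi(\tau\sigma\tau^{-1})=\varphi(g)\varphi'(\sigma)\varphi(g)^{-1}$, that is,
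\begin{equation}\label{eq:commutator}
\theta(\sigma)=\varphi(\sigma)^{-1}\varphi(g)^{-1}\varphi(\sigma)\varphi(g).
\end{equation}
By \eqref{eq:H} we get $\theta_1(\sigma)=\theta_2(\sigma)=0$. Now \eqref{eq:pattern} shows that $\theta_1+\psi_1$ and $\theta_2+\psi_2$ are unramified outside $N$. By (R1) they vanish on $\Delta$. Thus $\psi(\sigma)=0$, so $\varphi(\sigma)$ is central, and \eqref{eq:commutator} gives $\theta_3(\sigma)=0$. This proves the claim.

Let $A_1$ and $A_2$ be the supports of $\theta_1$ and $\theta_2$. Neither contains $\q_0$, and by \eqref{eq:pattern} the support of $\theta_3$ is $A_1\cap A_2$. So the disjoint sets
$$A_1\cap A_2,\qquad A_1\setminus A_2,\qquad A_2\setminus A_1$$
are all supports of admissible characters. If two of them were non-empty, then these two and the complement of their union would contradict (R2). Hence $A_1=\emptyset$, or $A_2=\emptyset$, or $A_1=A_2$. By \eqref{eq:pattern}, one of the characters $\psi_1$, $\psi_2$, $\psi_1+\psi_2$ of $\Gamma_{K_1}$ is then unramified outside $N$. That character vanishes on $\Gamma_{K_2}$.
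\end{proof}

We now fix the sequence of Theorem \ref{thm:stable}. Let $F_1\subset F_2\subset\cdots$ be finite Galois extensions of $\IQ$ with union $\Qbar$. Using Proposition \ref{prop:rigid}, choose successively
\begin{equation}\label{eq:Dn}
D_n\ \text{ rigid for }\ (F_n,\ 2\cdot n!\cdot D_1\cdots D_{n-1}).
\end{equation}
The $D_n$ are pairwise coprime. In particular, a number field contains only finitely many of the $\sqrt{D_n}$.

A \emph{new family} on a curve $X$ over a number field $K$ is a family of points
$$x_n\in X\big(K(\sqrt{D_n})\big)\setminus X(K),$$
indexed by an infinite set of integers $n$, whose members form an integral set. Since $K(x_n)=K(\sqrt{D_n})$, each point occurs only finitely often in the family. After finitely many members are discarded, the family remains new over any given finite extension of $K$. We will enlarge $K$ and pass to infinite subfamilies freely.

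\begin{lemma}\label{lem:lift}
Let $(x_n)$ be a new family on $X$, and let $W\subset H^1(X)$ be large. Then there is a non-zero $\chi\in W$ such that, after enlarging $K$, an infinite subfamily of $(x_n)$ is the image of a new family on $X_\chi$.
\end{lemma}
\begin{proof}
Take $Y\to X$ from Lemma \ref{lem:cover}, and enlarge $K$ so that $Y$ and the right action of $H$ are defined over $K$. Let $N$ be an even integer as in Lemma \ref{lem:integral}(b). Choose $y_n\in Y(\Qbar)$ above $x_n$. The rule $\sigma y_n=y_n\varphi_n(\sigma)$ defines a homomorphism $\varphi_n:\Gamma_{K(\sqrt{D_n})}\to H$ that is unramified outside $N$.

By \eqref{eq:Dn}, Proposition \ref{prop:key} applies to $\varphi_n$ for all large $n$. The same linear form $\ell$ occurs for infinitely many $n$. For these $n$, the image of $y_n$ in the corresponding quotient $X_\chi$ of $Y$ is defined over $K_2(\sqrt{D_n})$. For large $n$ it is not defined over $K_2$, because $x_n$ is not. These images form an integral set by Lemma \ref{lem:integral}(a).
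\end{proof}

\section{Proof of Theorem \ref{thm:stable}}

We must show that no hyperbolic curve carries a new family. Suppose that one does.\\

\noindent\emph{Step 1: there is a new family on a projective curve of genus at least $13$.}
Apply Lemma \ref{lem:lift} repeatedly with $W=H^1(X)$. Each application doubles $2g-2+r$. So we reach a curve $X$, carrying a new family, with $g\geq13$ or $r\geq56$.

In the second case, choose two disjoint sets of $28$ punctures. As $28$ is even, each of them is the set of punctures at which some element of $H^1(X)$ ramifies. These two elements span a large subspace, and every non-zero element of this subspace ramifies at $28$ or more punctures. One more application of Lemma \ref{lem:lift} gives a new family on a curve whose genus $g'$ satisfies $2g'-2\geq2(2g-2)+28\geq24$.

In either case we pass to the smooth compactification. From now on $X$ is projective of genus $g\geq13$, and $(x_n)$ is a new family on $X$.\\

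\noindent\emph{Step 2: the family comes from a double cover.}
Here we follow the analysis of curves in symmetric products by Abramovich and Harris \cite{AbramovichHarris}, and by Harris and Silverman \cite{HarrisSilverman}. Let $x_n'\neq x_n$ be the conjugate of $x_n$ over $K$. Passing to a subfamily, we can assume that the pairs $(x_n,x_n')$ lie in, and are dense in, an irreducible closed subvariety $\Lambda\subset X\times X$. Both projections $p_1,p_2:\Lambda\to X$ are non-constant.

Enlarge $K$ so that $X$ has a rational point, and use this point to embed $X$ in its Jacobian $J$. Let $\mu:X\times X\to J$ be the sum map. We have $\mu(x_n,x_n')\in J(K)$. By Theorem \ref{thm:Faltings}, $\mu(\Lambda)$ is a translate of an abelian subvariety $B$. If $\Lambda$ were $X\times X$, then $B$ would have dimension at most $2$ and would contain $X$, which generates $J$. Hence $\Lambda$ is a curve and $\dim B\leq1$.

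There are thus linearly independent regular differentials $\omega_1,\dots,\omega_{g-1}$ on $X$ that come from invariant forms on $J$ vanishing on $B$. They satisfy $p_1^*\omega_i=-p_2^*\omega_i$ on the smooth locus of $\Lambda$. Let $C$ be the normalisation of the image of $(\omega_1:\dots:\omega_{g-1}):X\to\IP^{g-2}$, and let $\phi:X\to C$ be the induced map. The ratios $\omega_i/\omega_j$ generate the function field of $C$, so $\phi\circ p_1=\phi\circ p_2$. In particular $\phi(x_n)=\phi(x_n')$, and $\deg\phi\geq2$. On the other hand, the image of $X$ spans $\IP^{g-2}$ and so has degree at least $g-2$. Therefore $(g-2)\deg\phi\leq2g-2$, which forces $\deg\phi=2$.

Enlarge $K$ so that $C$ and $\phi$ are defined over $K$, and write $K(X)=K(C)(\sqrt{f_0})$. The points $P_n=\phi(x_n)$ lie in $C(K)$, and each of them occurs finitely often. By the Mordell conjecture, $C$ has genus at most $1$. By the Riemann--Hurwitz formula, $\phi$ has at least $2g-2\geq24$ branch points; these are the points at which $f_0$ has odd order. Whenever $P_n$ is not a zero or pole of $f_0$ we have $K(x_n)=K(\sqrt{f_0(P_n)})$, and hence
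\begin{equation}\label{eq:f0}
f_0(P_n)\in D_nK^{\times2}.
\end{equation}

\noindent\emph{Step 3: the contradiction.}
Choose three disjoint sets $B_1,B_2,B_3$ of six branch points each. Since $\mathrm{Pic}^0(C_{\Qbar})$ is divisible, there are functions $f_i\in\Qbar(C)$ that have odd order exactly at the points of $B_i$. For non-empty $I\subset\{1,2,3\}$ put $f_I=\prod_{i\in I}f_i$. Each of $f_I$ and $f_0f_I$ has odd order at six or more points. Consequently the double covers of $C$ given by
\begin{equation}\label{eq:curves}
z^2=f_I\qquad\text{and}\qquad z^2=f_0f_I
\end{equation}
are irreducible and have genus at least $2$. Moreover, $f_I\circ\phi$ is not a square in $\Qbar(X)$, and it has even order at every point of $X$. Its square root therefore defines a connected \'etale double cover of $X$. These seven covers correspond to the non-zero elements of a three-dimensional subspace $W\subset H^1(X)$.

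Apply Lemma \ref{lem:lift} to $W$. After enlarging $K$ we find an $I$ such that $f_I\in K(C)$, and such that $f_I(P_n)$ is a non-zero square in $K(\sqrt{D_n})$ for infinitely many $n$. For these $n$, either $f_I(P_n)$ or $D_nf_I(P_n)$ is a square in $K$. By \eqref{eq:f0}, one of the two curves \eqref{eq:curves} has infinitely many $K$-rational points. This contradicts the Mordell conjecture, and Theorem \ref{thm:stable} is proved.\qed

\section{Proofs of Theorem \ref{thm:main} and of Corollaries \ref{cor:unit} and \ref{cor:twists}}

\noindent\emph{Proof of Theorem \ref{thm:main}.}
Consider the triples $(K,X,\Sigma)$ in which $K$ is a number field, $X$ is a hyperbolic curve given as a closed subvariety of a projective or affine space over $K$, and $\Sigma$ is as follows. In the projective case $\Sigma=X(\Qbar)$. In the affine case $\Sigma$ is the set of points with coordinates in $\Zbar[1/N]$, for some $N$. These sets are integral, and every integral set on $X$ is contained in one of them. There are countably many triples, and we list them as $(K_i,X_i,\Sigma_i)_{i\geq1}$.

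We define indices $n_1<n_2<\cdots$ and fields $M_j=\IQ(\sqrt{D_{n_1}},\dots,\sqrt{D_{n_j}})$ inductively, with $M_0=\IQ$. Suppose that $M_{j-1}$ is given. We apply Theorem \ref{thm:stable} over the number fields $K_iM_{j-1}$ with $i\leq j$. It shows that every sufficiently large choice of $n_j$ gives
$$\Sigma_i\cap X_i(K_iM_j)=\Sigma_i\cap X_i(K_iM_{j-1})\qquad(1\leq i\leq j).$$
Make such a choice, and let $L=\bigcup_jM_j$. Since the $D_n$ are pairwise coprime, $L$ has infinite degree, and different sequences $(n_j)$ give different fields. There are infinitely many choices at every step, so we obtain uncountably many fields. For each $i$ we have
$$\Sigma_i\cap X_i(K_iL)=\Sigma_i\cap X_i(K_iM_{i-1}),$$
and this set is finite because Siegel's theorem holds over number fields.

Now let $L'/L$ be finite, let $X$ be a hyperbolic curve over $L'$, and let $\Sigma\subset X(\Qbar)$ be integral. There is a number field $K\subset L'$ such that $L'=KL$ and $X$ is defined over $K$. So for some $i$ we have $K=K_i$, $X=X_i$ and $\Sigma\subset\Sigma_i$. Hence $\Sigma\cap X(L')$ is finite.\qed\\

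\noindent\emph{Proof of Corollary \ref{cor:unit}.}
Part (a) is the case $X=\IP^1\setminus\{0,1,\infty\}$. A curve as in (b) has a Legendre parameter $\lambda\in L'$, and
$$j=2^8\frac{(\lambda^2-\lambda+1)^3}{\lambda^2(1-\lambda)^2}\in\Zbar[1/N].$$
The numbers $\lambda^{\pm1}$ and $(1-\lambda)^{\pm1}$ are roots of the monic polynomial $(t^2-t+1)^3-2^{-8}jt^2(1-t)^2$. Thus $\lambda$ and $1-\lambda$ are units of $\cO_{L'}[1/(2N)]$, and (b) follows from (a).\qed\\

\noindent\emph{Proof of Corollary \ref{cor:twists}.}
For large $n$, a solution gives a point $(x,y\sqrt{D_n})$ on the curve $z^2=f(x)$ that is defined over $K(\sqrt{D_n})$ but not over $K$. For (a), apply Theorem \ref{thm:stable} to the smooth projective model, which has genus at least $2$. For (b), apply it to the affine curve. This curve is hyperbolic, and its points with $x\in\Zbar[1/N]$ form an integral set by Lemma \ref{lem:integral}(a).\qed

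\end{document}
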